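\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xcolor,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}{Definition}
\newtheorem{mdresult}{Result}
\newenvironment{result}
 {\begin{mdframed}[backgroundcolor=gray!15,hidealllines=true]\begin{mdresult}}
 {\end{mdresult}\end{mdframed}}
\newenvironment{tbox}{\begin{mdframed}}{\end{mdframed}}

\newcommand{\MM}{\mathsf{MM}}
\newcommand{\VC}{\mathsf{VC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\est}{\mathsf{est}}

\title{Hubs Hide Matchings: The PRAM Complexity of\\
Approximate Matching and Vertex Cover}
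\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum matching and minimum vertex cover can be approximated in $O(\log\log n)$
rounds of massively parallel computation (MPC). These algorithms are valued for
being exponentially faster than the classical PRAM algorithms. However, that
comparison is with the PRAM algorithms that happen to be known. As far as we
know, it has been open even whether a constant-factor approximation can be
computed in \emph{constant} time on a CRCW PRAM with polynomially many processors.

\smallskip
We determine the time that both problems require on such a machine:
\begin{itemize}
\item An $\alpha$-approximation needs
$\Omega(\log n/(\log\alpha+\log\log n))$ time. The bound is unconditional. It
allows randomization, unlimited local computation and unlimited word size, and
it applies already to estimating the optimum value in a bipartite graph.
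\item The bound is tight for every $\alpha\ge 2+\eps$. In particular, all ratios
from $2+\eps$ to $\mathrm{polylog}(n)$ take $\Theta(\log n/\log\log n)$ time.
\end{itemize}
Thus the exponential advantage of MPC on these problems is provable. It also
follows that a depth-$d$ circuit for any constant-factor approximation has size
$\exp(n^{\Omega(1/d)})$, for every fixed $d$.

\smallskip
The proof hides a large matching under many layers of edges, all of which touch
a small set of hub vertices. Its main ingredient is a new switching lemma, which
shows that one layer of hubs absorbs one step of any PRAM.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A step of a PRAM can be simulated in $O(1)$ rounds of the massively parallel
computation (MPC) model~\cite{KSV10,GSZ11}. Much of the theory of MPC therefore
asks for which problems one can do substantially better than this simulation.
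Approximate matching became the main test case. The PRAM algorithms of Israeli
and Itai~\cite{II86} and of Luby~\cite{Luby86} give $2$-approximations to
matching and vertex cover in $O(\log n)$ time. With near-linear memory per
machine, Czumaj et al.~\cite{CLM18} approximated matching in
$O((\log\log n)^2)$ MPC rounds. Assadi, Bateni, Bernstein, Mirrokni and
Stein~\cite{ABB19} then obtained $O(\log\log n)$ rounds for both problems; see
also~\cite{GGK18,BHH19}.

It is natural to read these results as exponential speedups that come from the
large local memory of an MPC machine. This reading presumes that a PRAM really
needs about $\log n$ steps to approximate a matching. We are not aware of any
earlier proof of this for the concurrent-write PRAM, or even of a super-constant
lower bound for large constant ratios.

In this paper we prove that the presumption is correct. We also determine the
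tradeoff between time and approximation ratio up to a constant factor in the time.

\subsection{The PRAM Baseline}

We work with the \emph{ideal priority CRCW PRAM} of Beame and
H\aa stad~\cite{BH89}, defined in Section~\ref{sec:pram}. Its processors have
unlimited computational power and its memory cells have unlimited size. Any
number of processors may access a cell at once. Such a machine can collect the
whole input at one processor, and hence solve any graph problem, in $O(\log n)$
steps.

Beame and H\aa stad showed that, with polynomially many processors, parity and
majority need $\Omega(\log n/\log\log n)$ steps. This bound passes to problems
that involve exact counting. For example, a \emph{maximal} matching of $K_{a,b}$
reveals whether $a\ge b$. Approximation removes this source of hardness, because
approximate counting takes constant time~\cite{Sto83,Ajt93}. Random sampling and
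estimating degrees, the main operations in approximation algorithms for
matching, are thus almost free. The question is whether they must be applied
many times in sequence.

\subsection{First Result: A Lower Bound for Every Approximation Ratio}

\begin{result}\label{res:lower}
A randomized CRCW PRAM with polynomially many processors needs
\[
\Omega\Big(\frac{\log n}{\log\alpha+\log\log n}\Big)
\]
time to compute an $\alpha$-approximate maximum matching or minimum vertex cover.
The same holds for estimating the size of either one within a factor $\alpha$.
\end{result}

The bound holds on bipartite graphs, for both adjacency matrices and adjacency
arrays, and even if the degree of every vertex is known in advance.
Theorem~\ref{thm:lower} states it for any number of processors.

\paragraph{\underline{First implication: MPC.}}
The $O(\log\log n)$-round algorithms of~\cite{ABB19,GGK18} are exponentially
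faster than \emph{every} PRAM algorithm with polynomially many processors, even
one that is allowed a polylogarithmic ratio. Likewise, the
$\widetilde O(\sqrt{\log n})$-round algorithms of Ghaffari and
Uitto~\cite{GU19} for strongly sublinear memory are almost quadratically faster.
Result~\ref{res:lower} does not bound MPC rounds from below, and we do not
settle whether $O(\log\log n)$ rounds are optimal with near-linear memory.

\paragraph{\underline{Second implication: circuits.}}
A PRAM with $S$ processors evaluates an AND/OR/NOT circuit with unbounded
fan-in, depth $d$ and $S$ wires in $O(d)$ steps~\cite{SV84}. Hence
Theorem~\ref{thm:lower} gives the following.

\begin{corollary}
If a depth-$d$ circuit of size $S$ estimates the maximum matching size of
$n$-vertex graphs within a factor $\alpha$, then
$\alpha\cdot\log(Sn)\ge n^{\Omega(1/d)}$. In particular, no
$n^{o(1)}$-approximation to matching or vertex cover is computable in
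$\mathsf{AC}^0$.
\end{corollary}

\paragraph{\underline{Third implication: distributed algorithms.}}
Davies-Peck~\cite{DP26} recently gave $(2+\eps)$-approximations to both problems
in $O(\log n/\log^2\log n)$ rounds of the LOCAL model. By
Result~\ref{res:lower}, no PRAM with polynomially many processors is this fast,
although its communication is not confined to the edges of the graph.

\subsection{Second Result: The Bound Is Tight}

\begin{result}\label{res:upper}
Fix $\eps>0$ and let $2+\eps\le\alpha\le n$. A randomized CRCW PRAM with
polynomially many processors and $O(\log n)$-bit words can compute
$\alpha$-approximations to both problems in
$O(\log n/(\log\alpha+\log\log n))$ time.
\end{result}

The algorithm is the distributed algorithm of Bar-Yehuda, Censor-Hillel and
Schwartzman~\cite{BCS17}, adapted to use only approximate sums. It contains no
substantially new idea, and we include it to show that
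Result~\ref{res:lower} cannot be improved.

\subsection{Our Techniques}

Declare a small random fraction of the vertices to be \emph{hubs}, and join them
to the other vertices at random. The new edges have a small vertex cover, but
they can far outnumber the edges that they are meant to hide. A PRAM recognizes
the hubs by their degrees in constant time. We therefore split the remaining
vertices into random blocks and repeat the construction inside each block at a
lower density. After $T$ levels, the final blocks are either all empty or all
contain sparse random graphs. The first case has a small vertex cover, and the
second has a large matching.

We move from one case to the other by changing one final block at a time. For a
given final block, we follow the chain of blocks that contain it, and at each
level we fix all edges outside the current block. Our switching lemma shows that
each level undoes the effect of one PRAM step. After $T$ levels, the output of a
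$T$-step machine is a shallow decision tree on the final block, and such a tree
is unlikely to find any edge there.

Two features of the construction make the switching lemma possible. First, all
children of a block share the same hubs. So the hubs are a small minority of the
block, as the vertex cover requires, and yet they greatly outnumber any
\emph{one} child, as a switching argument requires. Second, a hub has only a
small fraction of its possible edges. So a short list of absent edges cannot
certify that a vertex is not a hub.

\paragraph{Comparison of techniques.}
Switching lemmas in this form are due to H\aa stad~\cite{Has86}. Our
step-by-step simplification of a PRAM follows Beame and H\aa stad~\cite{BH89},
and our proof of the lemma uses Razborov's encoding method~\cite{Raz95}. The
closest earlier lemma that we know is Beame's lemma for small
cliques~\cite{Bea90}, which also leaves free the edges inside a random vertex
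set. There the other edges are set independently with a common bias. Here they
depend on the roles of their endpoints, so changing the role of one vertex
changes many edges that were already fixed.

\subsection{Related Work}

Hiding a matching behind a few vertices of high degree is a familiar idea. It
underlies lower bounds for sublinear-time algorithms~\cite{PR07} and linear
sketches~\cite{AKLY16}. Multi-level versions appear in the
$\Omega(\sqrt{\log n/\log\log n})$ LOCAL bound of Kuhn, Moscibroda and
Wattenhofer~\cite{KMW16}, and in the $\Omega(\log\log n)$ bounds for blackboard
protocols~\cite{ANRW15} and dynamic streams~\cite{ABK25}. Our hard distribution
owes its general shape to these constructions. Their proofs limit the
information that an algorithm can see or store. They do not apply to a PRAM,
which can read its entire input in one step.

For MPC with strongly sublinear memory, Ghaffari, Kuhn and Uitto~\cite{GKU19}
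proved an $\Omega(\log\log n)$ bound for component-stable algorithms under a
conjecture on connectivity; see also~\cite{CDP21}. An unconditional
super-constant bound with polynomially many machines would separate
$\mathsf{NC}^1$ from $\mathsf{P}$~\cite{RVW18}. On a PRAM without concurrent
writes, even the OR function needs $\Omega(\log n)$ time~\cite{CDR86}. This is
why we study the concurrent-write model.

\section{Preliminaries}

\paragraph{Notation.}
We write $\MM(G)$ and $\VC(G)$ for the sizes of a maximum matching and a minimum
vertex cover of $G$. An $\alpha$-estimate of a value $z$ is a number in
$[z/\alpha,\alpha z]$. Logarithms are in base two, and $n$ is sufficiently large
throughout.

\subsection{The CRCW PRAM Model}\label{sec:pram}

An ideal priority CRCW PRAM has $N$ processors and infinitely many shared cells.
States of processors and contents of cells range over arbitrary sets. In one
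step, each processor first reads a cell determined by its state. It then moves
to a new state, which is an arbitrary function of its old state and the value it
read. Finally it may write to one cell, with the address and value determined by
its new state. If several processors write to the same cell, the one of lowest
index succeeds. A randomized machine is a distribution over deterministic ones,
and it must be correct with probability at least $2/3$ on every input.

A graph is given as an adjacency matrix, as a list of edges, or as adjacency
arrays together with the degrees. Each cell holds one entry, and lists and
arrays may be in any order. Our lower bound holds even if all three forms are
supplied. A machine that outputs a matching or a vertex cover flags, in one
designated cell per vertex, the vertices that are matched or chosen.

\begin{proposition}[Approximate counting~\cite{Sto83,Ajt93}]\label{prop:count}
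For every constant $\delta>0$, there are circuits of constant depth and
polynomial size that, given a bit string with $z$ ones, output a number in
$[z,(1+\delta)z]$. Hence this task takes $O(1)$ time on a CRCW PRAM with
polynomially many processors.
\end{proposition}

\subsection{Decision Trees and Decision Lists}

We identify an edge with the Boolean variable that indicates its presence.
Decision trees query such variables and may have arbitrary values at their
leaves. A \emph{term} of width $\ell$ is a conjunction of at most $\ell$
literals on distinct variables. A \emph{decision list} of width $\ell$ is a
finite sequence of such terms, each with a value, in which every assignment
satisfies at least one term. It outputs the value of the first satisfied term.
The leaves of a decision tree of depth $\ell$ form a decision list of width
$\ell$. Fixing some variables increases neither depth nor width.

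\subsection{Basic Graph Theory Facts}

A fractional matching is a vector $x\ge0$ on the edges such that every
\emph{load} $x(v):=\sum_{e\ni v}x_e$ is at most $1$. Its size is
$|x|:=\sum_e x_e$.

\begin{fact}\label{fact:duality}
Every fractional matching $x$ of $G$ has $|x|\le\VC(G)$. In particular,
$\MM(G)\le\VC(G)$.
\end{fact}

Our hard instances are subgraphs of one fixed \emph{host} graph.

\begin{lemma}\label{lem:host}
There is a graph $H$ on a set $V$ of $n$ vertices such that:
\begin{enumerate}
\item[(H1)] every degree is at most $2\sqrt n$;
\item[(H2)] every set of $j\le n^{1/4}$ vertices spans at most $8j$ edges;
\item[(H3)] every set of $j\ge n^{3/4}$ vertices spans at least
$j^2/(8\sqrt n)$ edges.
\end{enumerate}
\end{lemma}

The routine proof is in Appendix~\ref{app:host}. We fix such an $H$ for the rest
of the paper.

\section{Warmup: Why Not Reduce from Parity?}

Lower bounds of the form $\Omega(\log n/\log\log n)$ are usually proved by a
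reduction from parity in which each produced bit depends on few input bits. No
such reduction can create a large gap in the matching size.

\begin{proposition}
Let $y\mapsto G_y$ map $\{0,1\}^m$ to graphs on a fixed vertex set, and suppose
that the presence of each edge depends on at most $\ell$ bits of $y$. Then for
every $y$ there is a $y'$ of the opposite parity with
$\MM(G_{y'})\ge(1-\ell/m)\cdot\MM(G_y)$.
\end{proposition}
\begin{proof}
Fix a maximum matching of $G_y$ and flip a uniformly random bit of $y$. Each
edge of the matching survives with probability at least $1-\ell/m$.
\end{proof}

We therefore apply random restrictions to the matching problem itself. The
standard restrictions set edges to $1$ independently. As soon as they set many
more than $n$ edges to $1$, they create a large matching and so determine the
answer. We need restrictions whose $1$-edges have a small vertex cover.

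\section{A Switching Lemma for Hub Restrictions}

Fix a set $W\subseteq V$ and a set $H'$ of host edges, each of which has at
least one endpoint in $W$.

\begin{definition}[Hub restriction]\label{def:hub}
Let $\sigma,p\in(0,1)$. Put each vertex of $W$ in a set $U$ with probability
$\sigma$, and each edge of $H'$ in a set $P$ with probability $p$, all
independently. Call the vertices of $W\setminus U$ \emph{hubs}. The
$(\sigma,p)$-hub restriction $(U,P)$ treats an edge $e\in H'$ as follows:
\begin{itemize}
\item if $e\in P$ and some endpoint of $e$ is a hub, then $e$ is set to $1$;
\item if $e\in P$ and both endpoints of $e$ are in $U$, then $e$ is left
\emph{free};
\item otherwise $e$ is set to $0$.
\end{itemize}
\end{definition}

Note that a hub can have edges to $V\setminus W$, while a vertex of $U$ cannot.

\begin{lemma}[Hub Switching Lemma]\label{lem:switch}
Let $f$ be a decision list of width $\ell\ge1$ over $H'$. Let
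$p\le 1/(2\ell)$, and let $s\le n^{1/4}$ be a positive integer. Under a
$(\sigma,p)$-hub restriction, the probability that $f$ has no decision tree of
depth at most $8s$ is at most
\[
\Big(2^{11}\cdot\ell\cdot\frac{\sigma}{1-\sigma}\Big)^{s}.
\]
\end{lemma}

We first describe a decision tree for the restricted function. We then show that
a restriction for which this tree is deep can be recovered from a much more
likely restriction and a little advice.

\subsection{The Canonical Decision Tree}

Fix $(U,P)$. The tree maintains a set $Q\subseteq U$ of \emph{exposed} vertices,
and it has queried exactly the free edges with both endpoints in $Q$. An edge is
\emph{pending} if it lies in $P$, has no hub endpoint, and has an endpoint in
$U\setminus Q$. Every other edge is \emph{known}. There are three kinds of known
edges:
\begin{enumerate}
\item[(K1)] edges outside $P$, which have value $0$;
\item[(K2)] edges of $P$ with a hub endpoint, which have value $1$;
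\item[(K3)] edges of $P$ whose endpoints in $W$ all lie in $Q$. Such an edge has
its queried value if both endpoints are in $Q$, and value $0$ otherwise.
\end{enumerate}
An edge of $P$ from $U\setminus Q$ to $V\setminus W$ counts as pending, although
the restriction sets it to $0$. This ensures that turning an unexposed vertex
into a hub changes no known value. We say that a term is \emph{refuted} if one
of its literals is false on a known edge.

\begin{tbox}
\textbf{The canonical tree.} Start with $Q=\emptyset$ and repeat:
\begin{enumerate}
\item Let $C$ be the first term of $f$ that is not refuted.
\item If $C$ has no pending edge, output its value and stop.
\item Otherwise, add to $Q$ every vertex of $U\setminus Q$ that is an endpoint
of a pending edge of $C$. Query the new free edges inside $Q$ in a fixed order.
\end{enumerate}
\end{tbox}

The term $C$ exists because the input satisfies some term. When the procedure
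stops, $C$ is satisfied and all earlier terms are false, so the output is
correct. Each iteration that does not stop enlarges $Q$ and makes all edges of
its term known. A known edge never becomes pending again.

Call $(U,P)$ \emph{bad} if $|Q|$ reaches $s$ on some assignment to the free
edges. If $(U,P)$ is not bad, then the tree has depth at most $8s$ by~(H2).

\subsection{Proof of Lemma~\ref{lem:switch}}

For each bad $(U,P)$, fix one run in which $|Q|$ reaches $s$, and suppose that
this first happens in iteration $m\le s$. For $j\le m$, let $C_j$ be the term of
iteration $j$ and let $Q_j$ be the set of vertices exposed in it. Discard
vertices from $Q_m$ so that $\sum_j|Q_j|=s$. Let $Z_j$ be the set of edges that
are negated in $C_j$ and are pending at the start of iteration $j$. The sets
$Z_j$ are disjoint, because all edges of $C_j$ are known in later iterations.
Define
\[
U^*:=U\setminus(Q_1\cup\dots\cup Q_m),\qquad
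P^*:=P\setminus(Z_1\cup\dots\cup Z_m).
\]
The \emph{advice} for $(U,P)$ consists of:
\begin{enumerate}
\item the sequence $|Q_1|,\dots,|Q_m|$, which has at most $2^s$ possibilities;
\item the position of each vertex of each $Q_j$ among the at most $2\ell$
vertices of $C_j$, with at most $(2\ell)^s$ possibilities in total;
\item the answers to the queries of iterations $1,\dots,m-1$, padded to $8s$
bits, which suffices by~(H2);
\item for each $j$, the subset of $\{1,\dots,\ell\}$ giving the positions of
$Z_j$ in $C_j$.
\end{enumerate}

\begin{claim}\label{clm:decode}
The pair $(U^*,P^*)$ and the advice determine $(U,P)$.
\end{claim}
\begin{proof}
We recover the iterations in order. Suppose that we have recovered $Q_i$, $Z_i$
and the queried values for all $i<j$. Write $Q_{<j}:=\bigcup_{i<j}Q_i$. We can
then form
\[
U_j:=U^*\cup Q_{<j},\qquad P_j:=P^*\cup\bigcup_{i<j}Z_i .
\]
Classify the edges as known or pending with respect to the restriction
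$(U_j,P_j)$, the exposed set $Q_{<j}$ and the recovered answers. Call this the
\emph{decoder's view}. Call the classification at the start of iteration $j$ of
the fixed run the \emph{true view}. We show that $C_j$ is the first unrefuted
term in the decoder's view.

Let $e$ be known in the true view. Every edge of $Z_j\cup\dots\cup Z_m$ is
pending in the true view, so $e\in P_j$ if and only if $e\in P$. Every true hub
is a hub for the decoder, and the two views have the same exposed set. Hence $e$
falls under the same case (K1), (K2) or (K3) in both views, with the same value.
It follows that, in the decoder's view, all terms before $C_j$ are refuted, and
no such edge $e$ refutes $C_j$.

Now let $e$ be an edge of $C_j$ that is pending in the true view. If $e$ is
negated in $C_j$, then $e\in Z_j$. So $e\notin P_j$, and the decoder gives it
the value $0$, which satisfies the literal. Suppose instead that $e$ appears
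positively. Then $e\notin Z_j$. Also $e\notin Z_i$ for $i>j$, because $e$ is
known after iteration $j$. So $e\in P_j$. Moreover, $e$ has an endpoint in
$U\setminus Q_{<j}$, which for the decoder is either a hub or an unexposed
vertex of $U_j$. Thus $e$ has value $1$ or is pending in the decoder's view. In
no case does $e$ refute $C_j$.

This identifies $C_j$, and the advice then gives $Q_j$ and $Z_j$. If $j<m$, we
must also recover the queries of iteration $j$. The free edges inside
$Q_1\cup\dots\cup Q_j$ are known after that iteration, so they lie in no $Z_i$
with $i>j$. They can therefore be listed from $P_{j+1}$, and their values read
from the advice. After iteration $m$ we have all the sets $Q_j$ and $Z_j$, and
hence $(U,P)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
For a bad pair $(U,P)$, independence gives
\[
\Pr[(U,P)]=\Pr[(U^*,P^*)]\cdot\Big(\frac{\sigma}{1-\sigma}\Big)^{s}
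\cdot\prod_{j=1}^m\Big(\frac{p}{1-p}\Big)^{|Z_j|}.
\]
By Claim~\ref{clm:decode}, distinct bad pairs with the same advice have distinct
images $(U^*,P^*)$. So for each fixed advice, the first factor sums to at most
$1$. Next we sum over the advice. In its fourth part, each of the $m\le s$
subsets contributes at most
\[
\sum_{Z\subseteq\{1,\dots,\ell\}}\Big(\frac{p}{1-p}\Big)^{|Z|}
=(1-p)^{-\ell}\le 2,
\]
since $p\le1/(2\ell)$. Including the other three parts, the probability of a bad
pair is at most
\[
2^s\cdot(2\ell)^s\cdot2^{8s}\cdot2^s\cdot\Big(\frac{\sigma}{1-\sigma}\Big)^s
=\Big(2^{11}\cdot\ell\cdot\frac{\sigma}{1-\sigma}\Big)^s.\qedhere
\]
\end{proof}

\section{PRAM Lower Bounds for Matching and Vertex Cover}

The following theorem is the formal version of Result~\ref{res:lower}.

\begin{theorem}\label{thm:lower}
Let $\alpha\ge1$. Suppose that a randomized ideal priority CRCW PRAM with $N$
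processors computes, on every $n$-vertex bipartite graph, an
$\alpha$-approximate maximum matching, an $\alpha$-approximate minimum vertex
cover, or an $\alpha$-estimate of the optimum size. Then its running time is
\[
\Omega\Big(\frac{\log n}{\log(\alpha\cdot\log(Nn))}\Big).
\]
This holds even on a family of graphs in which the degree of each vertex is
fixed in advance.
\end{theorem}

We derive it from a gap problem on subgraphs of the host. A \emph{local
encoding} maps each $G\subseteq H$ to initial memory contents in such a way that
every cell depends on at most one edge of $H$.

\begin{lemma}\label{lem:gap}
There is a constant $c>0$ with the following property. Let $g\ge4$, and let $T$
be an integer with
\[
1\le T\le \frac{c\log n}{\log(g\cdot\log(Nn))}.
\]
Under any local encoding, no randomized $T$-step machine with $N$ processors
distinguishes the graphs $G\subseteq H$ with $\MM(G)\ge n/4$ from those with
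$\VC(G)\le n/g$.
\end{lemma}

\subsection{The Hard Distribution}

We use the parameters
\[
s:=\lceil\log(Nn)\rceil,\quad p:=\frac1{32s},\quad \eta:=\frac1{100gT},\quad
b:=\Big\lceil\frac{2^{33}s}{\eta}\Big\rceil,\quad B:=b^T,\quad
q:=\frac1{800sB}.
\]
Since $T\le s$, we have $b^2/p\le(gs)^{O(1)}$. Hence, if $c$ is small enough,
\begin{equation}\label{eq:room}
2^{19}\cdot s\cdot B^2\cdot p^{-T}\le(gs)^{O(T)}\le\sqrt n .
\end{equation}
In particular, $s\le B\le n^{1/4}/8$. We call the $B$ words in
$\{1,\dots,b\}^T$ \emph{leaves}.

\begin{tbox}
\textbf{The distribution $\D_I$, for a set $I$ of leaves.} All choices are
independent.
\begin{enumerate}
\item Give every vertex a word of $T$ letters. Each letter is $0$ with
probability $\eta$, and is otherwise uniform in $\{1,\dots,b\}$.
\item Let $P_0$ be the edge set of $H$. For $t=1,\dots,T$, form $P_t$ by keeping
each edge of $P_{t-1}$ with probability $p$.
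\item \emph{Noise edges.} For each $t$, include an edge of $P_t$ if its
endpoints have the same first $t-1$ letters, none of these letters is $0$, and
at least one endpoint has $t$-th letter $0$.
\item \emph{Signal edges.} Include with probability $q$ each edge of $P_T$ whose
endpoints have the same word, provided that this word is a leaf in $I$.
\end{enumerate}
\end{tbox}

The presence of an edge depends only on the words of its endpoints and on its
own coins. We write $\D_{\mathrm{all}}$ for the case where $I$ contains every
leaf.

\begin{claim}\label{clm:sizes}
A graph $G\sim\D_\emptyset$ has $\VC(G)\le n/g$ with probability at least
$0.99$. A graph $G\sim\D_{\mathrm{all}}$ has $\MM(G)\ge n/4$ with probability at
least $0.98$.
\end{claim}
\begin{proof}
Let $V_0$ be the set of vertices whose word contains a $0$. Its expected size is
at most $T\eta n$, so $|V_0|\le n/g$ with probability at least $0.99$. Since
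$V_0$ covers all noise edges, the first statement follows.

For the second, fix words with $|V_0|\le n/g\le n/4$. If $\MM(G)<n/4$, then the
vertices outside $V_0$ that are missed by a maximum matching form an independent
set of size at least $n/4$. So fix any $A\subseteq V\setminus V_0$ with
$|A|\ge n/4$, and split it into at most $B$ parts according to the words. The
parts smaller than $n/(8B)$ hold at most $n/8$ vertices in total. Since
$n/(8B)\ge n^{3/4}$, property~(H3) shows that the other parts together span at
least
\[
\frac n8\cdot\frac{n}{8B}\cdot\frac1{8\sqrt n}=\frac{n^{3/2}}{512B}
\]
host edges. Each of these is a signal edge independently with probability
$p^Tq$. By~\eqref{eq:room}, the set $A$ is independent with probability at most
$\exp(-p^Tq\,n^{3/2}/(512B))\le e^{-n}$. A union bound over the at most $2^n$
sets $A$ completes the proof.
\end{proof}

\subsection{Adding One Leaf}

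\begin{lemma}\label{lem:leaf}
Fix a local encoding, a deterministic $T$-step machine with $N$ processors, a
set $I$ of leaves, and a leaf $a\notin I$. The acceptance probabilities of the
machine on $\D_I$ and on $\D_{I\cup\{a\}}$ differ by at most $8sq+2T/n^2$.
\end{lemma}

Generate the two graphs from the same words and coins, so that they differ only
in the signal edges of $a=(a_1,\dots,a_T)$. Let $X_t$ be the set of vertices
whose word begins with $a_1,\dots,a_t$, and let $H_t$ be the set of edges of
$P_t$ inside $X_t$. Thus $X_0=V$ and $H_0=P_0$. We reveal the randomness in $T$
stages.

\begin{tbox}
\textbf{Stage $t$.}
\begin{enumerate}
\item[(a)] Reveal the set $W$ of vertices in $X_{t-1}$ whose $t$-th letter is
$0$ or $a_t$. Reveal the whole word of each vertex in $X_{t-1}\setminus W$, and
all coins of the edges of $H_{t-1}$ that have no endpoint in $W$.
\item[(b)] Let $H'$ be the set of edges of $H_{t-1}$ with an endpoint in $W$.
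Reveal $U:=X_t$ and $P:=P_t\cap H'$.
\end{enumerate}
\end{tbox}

\begin{claim}\label{clm:stage}
Stage $t$ fixes every edge of $H_{t-1}\setminus H_t$, to the same value in both
graphs. Conditioned on everything revealed before it, part~(b) acts on $H'$ as a
$(\sigma,p)$-hub restriction with $\sigma/(1-\sigma)\le1/(\eta b)$, and its set
of free edges is $H_t$.
\end{claim}
\begin{proof}
Part~(a) fixes the edges of $H_{t-1}\setminus H'$. Their endpoints do not have
the word $a$, so the two graphs agree on them.

Before part~(b), all we know about the $t$-th letter of a vertex of $W$ is that
it is $0$ or $a_t$. So these vertices join $U$ independently, with odds
$\sigma/(1-\sigma)=(1-\eta)/(\eta b)$. The coins that decide whether the edges
of $H'$ lie in $P_t$ have not been revealed either.

Now consider $e\in H'$. Its endpoints have the same first $t-1$ letters, all
nonzero, so $e$ is not a noise edge of an earlier level. If $e\notin P_t$, then
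$e$ is absent. If $e\in P_t$ and it has an endpoint in $W\setminus U$, then it
is a noise edge of level $t$. If $e$ joins $U$ to $X_{t-1}\setminus W$, then its
endpoints have different nonzero $t$-th letters, and it is absent. The remaining
edges are exactly those of $H_t$. This agrees with Definition~\ref{def:hub}.
\end{proof}

After stage $t$, the input is a function of the edges in $H_t$ alone. Let
$\mathcal E_t$ be the event that, as functions of these edges, the state of
every processor and the content of every cell after $t$ steps have decision
trees of depth at most $8s$. The event $\mathcal E_0$ always holds, because the
encoding is local.

\begin{claim}\label{clm:step}
Conditioned on any outcome of the first $t-1$ stages that satisfies
$\mathcal E_{t-1}$, the event $\mathcal E_t$ fails with probability at most
$2/n^2$.
\end{claim}
\begin{proof}
The state of a processor after step $t$ has a decision tree of depth at most
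$16s$ over $H_{t-1}$: first find its old state, and then find the content of the
cell that it reads. Each leaf of this tree determines what the processor writes
and where. Hence at most $N\cdot2^{16s}$ cells can be written in step $t$. Every
other cell keeps its old tree.

The new content of a cell that can be written is a decision list of width $16s$.
To build the list, go through the processors in order of priority, and list the
leaves at which each one writes to this cell. Then append the leaves of the tree
for the old content.

Together with the processor states, we have at most $2N\cdot2^{16s}$ decision
lists of width $16s$, all determined before stage $t$. Part~(a) turns them into
decision lists over $H'$. By Claim~\ref{clm:stage}, we can apply
Lemma~\ref{lem:switch} to part~(b) with $\ell=16s$. Each list fails to have a
tree of depth at most $8s$ with probability at most
$(2^{15}s/(\eta b))^s\le2^{-18s}$. The total failure probability is at most
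$2N\cdot2^{-2s}\le2/n^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:leaf}]
By Claim~\ref{clm:step}, the event $\mathcal E_T$ holds with probability at
least $1-2T/n^2$. In that case the output is given by a decision tree of depth
at most $8s$ over $H_T$. In the graph from $\D_I$, all edges of $H_T$ are
absent. In the graph from $\D_{I\cup\{a\}}$, each is present with probability
$q$, independently of the $T$ stages. The outputs can differ only if an edge
queried on the all-zero path of the tree is present. This has probability at
most $8sq$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Suppose that such a machine exists. By Claim~\ref{clm:sizes}, it accepts
$\D_{\mathrm{all}}$ with probability at least $0.65$ and $\D_\emptyset$ with
probability at most $0.35$. For some fixing of its randomness, the two
probabilities still differ by at least $0.3$. On the other hand, add the $B$
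leaves to $I$ one at a time. By Lemma~\ref{lem:leaf}, the difference is at most
$B\cdot(8sq+2T/n^2)\le0.02$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

The adjacency matrix of $G$ is a local encoding. Its adjacency arrays are not,
since their lengths are the exact degrees. We deal with this by making the
degrees independent of $G$.

\begin{claim}\label{clm:encode}
Each $G\subseteq H$ can be mapped to a simple bipartite graph $G''$ on a fixed
set of at most $4n$ vertices, such that:
\begin{enumerate}
\item $\MM(G'')\ge2\MM(G)$ and $\VC(G'')\le2\VC(G)+O(n^{3/4})$;
\item the degree of each vertex of $G''$ does not depend on $G$;
\item the adjacency matrix of $G''$, and suitably ordered adjacency arrays and
edge list of $G''$, are local encodings of $G$.
\end{enumerate}
\end{claim}
\begin{proof}
Add two sets $Y$ and $Z$ of $k:=\lceil3n^{3/4}\rceil$ new vertices each. Assign
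distinct pairs $(y_e,z_e)\in Y\times Z$ to the host edges $e$, so that the pairs
of adjacent edges differ in both coordinates. This can be done greedily.
By~(H1), the edges adjacent to $e$ leave at least $(k-4\sqrt n)^2>n^{3/2}$
pairs available, and $H$ has at most $n^{3/2}$ edges.

Define a graph $G'$ as follows. For each host edge $e=uv$ with $u<v$, include
$uv$ and $y_ez_e$ if $e\in G$, and include $uy_e$ and $vz_e$ otherwise. By the
choice of the pairs, no edge can arise from two different host edges. In both
cases, $e$ contributes two edges in total and exactly one neighbor to each of
$u,v,y_e,z_e$. So the degrees are fixed, and we can reserve fixed positions for
$e$ in the arrays and in the edge list. Also $G\subseteq G'$, and $Y\cup Z$
covers all other edges of $G'$.

Let $G''$ be the bipartite double cover of $G'$. It has vertices $(v,0)$ and
$(v,1)$ for each vertex $v$, and edges $(u,0)(v,1)$ and $(u,1)(v,0)$ for each
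edge $uv$. Matchings and vertex covers of $G'$ lift to ones of twice the size,
and the other two properties are preserved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the machine work on graphs with $n_0$ vertices. Take a host on
$n:=\lfloor n_0/4\rfloor$ vertices, and let $g:=64\alpha^2$. We may assume that
$g\le n^{1/5}$, since otherwise the claimed bound is $\Omega(1)$. Given
$G\subseteq H$, run the machine on $G''$, padded with isolated vertices.

If $\MM(G)\ge n/4$, then both optimum values in $G''$ are at least $n/2$. If
$\VC(G)\le n/g$, then both are at most $4n/g=n/(16\alpha^2)$. Here we used
Claim~\ref{clm:encode} and Fact~\ref{fact:duality}. If the machine outputs a
solution rather than an estimate, apply Proposition~\ref{prop:count} with
$\delta=1$ to estimate the size of that solution. This costs $O(1)$ steps and
$n^{O(1)}$ further processors. Either way, we obtain a number that is at least
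$n/(2\alpha)$ in the first case and at most $n/(8\alpha)$ in the second.

So a machine with running time $T_0$ solves the gap problem in $T_0+O(1)$ steps
with $N+n^{O(1)}$ processors. Lemma~\ref{lem:gap} gives
$T_0+O(1)=\Omega(\log n/\log(\alpha\log(Nn)))$. The theorem follows because
$T_0\ge1$.
\end{proof}

\section{PRAM Algorithms for Matching and Vertex Cover}

We now prove Result~\ref{res:upper}.

\begin{theorem}\label{thm:upper}
Fix $\eps>0$ and let $2+\eps\le\alpha\le n$. A CRCW PRAM with $n^{O(1)}$
processors and $O(\log n)$-bit words can compute an $\alpha$-approximate minimum
vertex cover, and with probability at least $2/3$ an $\alpha$-approximate
maximum matching, in $O(\log n/\log(\alpha\log n))$ time.
\end{theorem}

\subsection{A Fractional Matching from Approximate Sums}

The following procedure adapts the requests and grants of~\cite{BCS17}. Fix a
rational constant $\delta\in(0,1/10]$. For a sum $z$ of nonnegative terms, let
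$\est(z)$ denote an estimate in $[z,(1+\delta)z]$.

\begin{tbox}
\textbf{Request and grant.} Start with $x=0$ and all vertices \emph{active}. In
each round:
\begin{enumerate}
\item Each active $v$ computes $L(v):=\est(x(v))$. If $L(v)\ge1-2\delta$, then
$v$ \emph{retires} and is no longer active.
\item Each active $v$ with $d(v)>0$ active neighbors requests the amount
$\delta/\est(d(v))$ from each of them.
\item Each active $v$ computes an estimate $R(v)$ of the total requested from
it. If $R(v)\le1-\delta-L(v)$, it grants all requests in full. Otherwise it
grants the fraction $(1-\delta-L(v))/R(v)$ of each request, and retires at the
end of the round. Each granted amount is added to $x$ on the corresponding edge.
\end{enumerate}
\end{tbox}

A round takes $O(1)$ time. We store the granted amounts separately and never add
them exactly. All nonzero terms in the sums above lie in $[n^{-3},1]$. To
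estimate a sum, round each term up to a multiple of $n^{-4}$, write it in unary,
and apply Proposition~\ref{prop:count} with $\delta/2$. The estimates can thus
be taken to be multiples of $n^{-4}$. Each granted amount is then a rational
number with $O(\log n)$ bits.

\begin{lemma}\label{lem:frac}
The vector $x$ is always a fractional matching, and every retired vertex has
load at least $1-3\delta$. Moreover, let $K>1$. If $v$ and one of its neighbors
are both active after $t+1$ rounds, then
\[
x(v)\ge(t-\log_K n)\cdot\frac{\delta}{2K}.
\]
\end{lemma}
\begin{proof}
Only vertices that are active after step~1 gain load in a round. Such a vertex
$v$ gains at most $\delta$ from its own requests, and at most $1-\delta-L(v)$
from its grants. Its earlier load was at most $L(v)$, so its load stays at most
$1$. A vertex that retires in step~1 has load at least
$(1-2\delta)/(1+\delta)\ge1-3\delta$. A vertex that retires in step~3 had load
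at least $L(v)/(1+\delta)$ and grants at least $(1-\delta-L(v))/(1+\delta)$. So
its load is also at least $1-3\delta$.

For the last statement, let $d_i$ be the value of $d(v)$ in round $i$, so that
$n\ge d_1\ge\dots\ge d_{t+1}\ge1$. Each neighbor counted by $d_{i+1}$ granted
the request of $v$ in round $i$ in full. Hence $v$ gained at least
$\delta d_{i+1}/(2d_i)$ in round $i$. At most $\log_Kn$ indices $i\le t$ have
$d_{i+1}<d_i/K$, and every other index contributes at least $\delta/(2K)$.
\end{proof}

\subsection{Rounding and Proof of Theorem~\ref{thm:upper}}

\begin{claim}\label{clm:round}
Given $x$, one can compute in $O(1)$ time a matching that has size at least
$|x|/40$ with probability at least $2/3$.
\end{claim}
\begin{proof}
Mark each edge $e$ independently with probability $\est(x_e)/5$, which lies in
$[x_e/5,x_e/4]$. Let $M$ consist of the marked edges that are adjacent to no
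other marked edge. A marked edge is in $M$ with probability at least $1/2$, so
$\Ex|M|\ge|x|/10$. If $|x|\ge1$, then comparing with the number of marked edges
gives $\Ex|M|^2\le|x|^2/16+|x|/4\le|x|^2$. By the Paley--Zygmund inequality,
$|M|\ge|x|/20$ with probability at least $1/400$.

Run $800$ independent trials. Add one more candidate that consists of a single
edge of the graph, if there is one, to handle the case $|x|<1$. Output the
candidate of largest estimated size, which loses at most a factor of two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run the procedure for $t+1$ rounds, with $t$ chosen below. Let $C$ consist of
the retired vertices and the active vertices that still have an active neighbor.
Then $C$ is a vertex cover.

First let $\alpha\ge\log n$. Take $\delta=1/10$, $K=\alpha/1600$ and
$t=\lceil\log_Kn\rceil+1$. By Lemma~\ref{lem:frac}, every vertex of $C$ has load
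at least $1/(20K)$, so $|C|\le40K|x|$. By Fact~\ref{fact:duality}, $C$ is an
$\alpha$-approximation. With probability at least $2/3$, Claim~\ref{clm:round}
gives a matching of size at least $|C|/(1600K)\ge\MM(G)/\alpha$.

Now let $\alpha<\log n$. Take $K=\sqrt{\log n}$, and let $t$ be the least
integer larger than $\log_Kn+2K/\delta$. Then $t=O(\log n/\log\log n)$. Since
loads are at most $1$, Lemma~\ref{lem:frac} shows that every vertex of $C$ has
retired. Hence $|C|\le2|x|/(1-3\delta)$, and $C$ is a $(2+\eps)$-approximation
when $\delta$ is small enough.

In this case $|x|\ge|C|/3\ge\MM(G)/3$, so Claim~\ref{clm:round} gives a matching
of expected size at least $\MM(G)/180$. As in~\cite{ABB19}, remove the matched
vertices and repeat the whole algorithm. Removing the vertices of a matching
lowers the maximum matching size by at least the size of that matching. So the
graph $G_r$ left after $r$ repetitions has
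$\Ex[\MM(G_r)]\le(179/180)^r\cdot\MM(G)$. The union $M$ of the matchings found
satisfies $\MM(G)\le2|M|+\MM(G_r)$. By Markov's inequality, a constant $r$
depending on $\eps$ makes $M$ a $(2+\eps)$-approximation with probability at
least $2/3$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:host}}\label{app:host}

Include each pair of vertices in $H$ independently with probability $n^{-1/2}$.
We show that each of the three properties fails with probability $o(1)$.

Property (H1) follows from a Chernoff bound and a union bound over the vertices.

For (H2), let $1\le j\le n^{1/4}$. The probability that some set of $j$ vertices
spans at least $8j$ edges is at most
\[
n^j\binom{\binom j2}{8j}n^{-4j}\le n^j\cdot j^{8j}\cdot n^{-4j}\le n^{-j},
\]
and these bounds sum to $o(1)$.

For (H3), a fixed set of $j\ge n^{3/4}$ vertices spans at least
$j^2/(4\sqrt n)$ edges in expectation. By a Chernoff bound, it spans fewer than
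$j^2/(8\sqrt n)$ edges with probability at most
$\exp(-j^2/(32\sqrt n))\le\exp(-jn^{1/4}/32)$. There are at most $n^j$ such
sets, so the total over all $j$ is again $o(1)$. \qed

\end{document}
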